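# Deterministic Distributed Weighted Min-Cut in Nearly-Optimal Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A network with $n$ vertices and hop-diameter $D$ can compute its exact minimum-weight cut in $\tilde O(\sqrt n+D)$ CONGEST rounds [Dory, Efron, Mukhopadhyay, Nanongkai, STOC'21], and in $\tilde O(D)$ rounds if it excludes a fixed minor [Ghaffari, Zuzic, PODC'22]. Both algorithms are Monte Carlo, because they search spanning trees packed in a random sample of the edges. The known deterministic versions pay a factor polynomial in the value of the cut.

We give a *deterministic* algorithm with the same round bounds, which are optimal up to polylogarithmic factors. It also yields deterministic min-cut algorithms with near-linear work and polylogarithmic depth, and with $\tilde O(n)$ cut queries. The main ingredients are a diffusion-based decomposition that takes polylogarithmically many rounds, and a procedure that grows many forests together and uses the current forests to derandomize the choice of their next edges.

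## 1 Introduction

**Min-cut.** The min-cut problem asks for a lightest set of edges whose removal disconnects a weighted graph with $n$ vertices and $m$ edges. We denote its weight by $\mathrm{OPT}$. Karger [Kar00] solved the problem in randomized near-linear time. Matching this deterministically took a long sequence of works. Kawarabayashi and Thorup [KT19] handled simple graphs (see also [HRW20]). For weighted graphs, Li [Li21] reached time $m^{1+o(1)}$, and Henzinger, Li, Rao and Wang [HLRW24] reached $\tilde O(m)$. These algorithms are sequential. Here and below, $\tilde O$ and $\tilde\Omega$ suppress factors polylogarithmic in $n$.

**Distributed min-cut.** In the CONGEST model the graph is also the communication network, and an edge carries $O(\log n)$ bits per round. Weights are polynomially bounded positive integers, and $D$ is the hop-diameter. Every vertex must learn $\mathrm{OPT}$ and its side of one minimum cut. This requires $\tilde\Omega(\sqrt n+D)$ rounds, even with randomization and approximation [DHK+11].

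**Previous works.** The lower bound was first matched by approximation algorithms [GK13, NS14]. Exact algorithms with sublinear round complexity followed for simple graphs [DHNS19, GNT20]. Dory, Efron, Mukhopadhyay and Nanongkai [DEMN21] then solved the exact weighted problem in $\tilde O(\sqrt n+D)$ rounds with high probability. Ghaffari and Zuzic [GZ22] strengthened this to $\tilde O(1)$ rounds of the Minor-Aggregation model, which gives $\tilde O(D)$ CONGEST rounds on excluded-minor graphs.

The last two algorithms follow Karger's two steps. The first step finds a few spanning trees, one of which has at most two edges in a minimum cut; the cut is then said to *2-respect* the tree. The second step finds the best 2-respecting cut of each tree. Ghaffari and Zuzic made the second step deterministic, but the first still depends on sampling. Without sampling one can pack $\tilde O(\mathrm{OPT})$ trees greedily [Tho07], and $\mathrm{OPT}$ may be any polynomial in $n$. We know of no earlier deterministic exact algorithm that is sublinear for all weights, even when $D$ is small.

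| Authors | Variant | Approximation | Deterministic | Rounds |
|---|---|---|---|---|
| [DHK+11] | weighted | $\mathrm{poly}(n)$ | (lower bound) | $\tilde\Omega(\sqrt n+D)$ |
| [GK13] | weighted | $2+\epsilon$ | no | $\tilde O(\sqrt n+D)$ |
| [NS14] | weighted | $1+\epsilon$ | no | $\tilde O(\sqrt n+D)$ |
| [GNT20] | simple | exact | no | $\tilde O(n^{0.8}D^{0.2}+n^{0.9})$ |
| [DEMN21], [GZ22] | weighted | exact | no | $\tilde O(\sqrt n+D)$ |
| [NS14] | weighted | exact | yes | $\tilde O(\mathrm{OPT}^4(\sqrt n+D))$ |
| [Tho07] with [GZ22] | weighted | exact | yes | $\tilde O(\mathrm{OPT}(\sqrt n+D))$ |
| Here | weighted | exact | yes | $\tilde O(\sqrt n+D)$ |

*Table 1: Min-cut in the CONGEST model.*

**Our results.** We remove all randomness from the main theorem of [DEMN21] and from the Minor-Aggregation algorithm of [GZ22].

**Theorem 1.1.** *A deterministic algorithm computes an exact min-cut of a weighted graph in $\tilde O(1)$ Minor-Aggregation rounds, and hence in $\tilde O(\sqrt n+D)$ CONGEST rounds.*

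The new part is a deterministic replacement for Karger's first step.

**Theorem 1.2.** *A deterministic $\tilde O(1)$-round Minor-Aggregation algorithm computes $\tilde O(1)$ spanning trees such that every cut of weight at most $\frac43\mathrm{OPT}$ 2-respects one of them.*

**Corollary 1.3.** *For polynomially bounded integer weights, a min-cut can be found deterministically*

1. *in $\tilde O(D)$ CONGEST rounds, if the graph excludes a fixed minor;*
2. *with $\tilde O(m)$ work and $\tilde O(1)$ depth on a PRAM;*
3. *with $\tilde O(n)$ cut queries.*

The earlier parallel algorithms with near-linear work and polylogarithmic depth are randomized [GG18, AB21], and the NC algorithm of Karger and Motwani [KM97] uses much more work. The best deterministic cut-query bound was $\tilde O(n^{3/2})$, due to Kenneth-Mordoch [Ken26] for simple graphs and to Lee [Lee26] for weighted graphs. Lee allows arbitrary real weights, which we do not. We have not optimized the power of $\log n$ in our bounds, and it is in the hundreds.

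Theorem 1.2 rests on three lemmas.

- *Core decomposition lemma.* After a small fraction of the weight is removed, every light cut splits the remaining parts very unevenly. This is essentially the strong partition of [KT19, HRW20, HLRW24], and diffusing from many sources to find it is an idea of [KT19]. Our contribution is a construction in polylogarithmically many rounds.
- *Cut covering lemma.* Given a forest that a light cut crosses few times, we control the cut through a few linear constraints, without knowing the cut. Li [Li21] introduced such constraints for derandomizing Karger's sampling, and derived them from a hierarchy of contractions. We derive them from the forest.
- *Forest growing lemma.* The covering lemma needs good forests, and good forests are what we want to construct. We resolve this by growing many forests at the same pace.

We also use a rounding procedure adapted from Ghaffari, Grunau and Rozhoň [GGR23], and the multiplicative weights method [PST95].

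## 2 Overview of the algorithm

This section is informal. Let $\lambda$ be a close lower estimate of $\mathrm{OPT}$, and call a cut *light* if its weight is at most $2\lambda$.

### 2.1 Basic notation: Tests

Suppose we grow $N$ forests by Borůvka steps, in which some components draw a random outgoing edge. Let $x(e)$ be the expected number of times that $e$ is drawn in a step, and let $y(e)$ be the actual number. We want to make the choices deterministically, so that $y$ is not much larger than $x$ on any light cut.

A *test* is an edge set over which a connected part of the network can take sums. Given tests of weight $\tilde O(\lambda)$, the method of conditional expectations keeps $y$ below $x+\tilde O(\sqrt N)$ on each of them. If every light cut is essentially a union of polylogarithmically many tests, the total error is negligible for a large polylogarithmic $N$. The task is therefore to find such tests.

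### 2.2 Simple example: Expanders

Suppose all weighted degrees are $\Theta(\lambda)$ and the conductance is $1/\mathrm{polylog}(n)$. Then the smaller side $S$ of a light cut has $\tilde O(1)$ vertices. Hash the vertices into $\tilde O(1)$ buckets. For each vertex and each bucket, make a test of the edges from the vertex to the bucket. The tests that go from $S$ to buckets avoiding $S$ are disjoint subsets of the cut. Averaged over a small hash family, they cover almost all of it.

### 2.3 The algorithm for general graphs

**(I) Cores.** The example only used that light cuts are very unbalanced. We partition any graph into *cores* with this property. The edges inside cores are handled as above, and we repeat on the remaining edges.

**(II) Fragments.** After a few repetitions the remaining degrees are far below $\lambda$, so light cuts need not be unbalanced. We restore the degrees by contracting subtrees of a forest $F$, called *fragments*. If the cut crosses $F$ few times, moving it off the fragments changes it very little.

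The fragments are rebuilt from $F$ in every repetition, so these errors only add up. In a hierarchy of contracted clusters they multiply, which is a central difficulty in [Li21, HLRW24]. If $F$ has $q$ components, the edges left uncontrolled at the end weigh much less than $\lambda q$.

**(III) Growing the forests.** The edges between $q\ge2$ components weigh at least $\lambda q/2$, so a Borůvka step can avoid the uncontrolled ones. We start with empty forests, which no cut crosses. By induction, a light cut crosses most forests few times. The tests of these forests then control the next step of all the forests.

**(IV) Reaching two crossings.** The growing procedure can also avoid expensive edges. We repeat it with multiplicatively updated costs, which brings the average number of crossings of a min-cut below three.

**Organization.** Section 3 gives the model and the cited tools. Section 4 constructs fragments and cores, and Section 5 derives the tests. Section 6 proves the rounding lemma, Section 7 grows the forests, and Section 8 proves the results stated above.

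## 3 Preliminaries

### 3.1 The model and assumptions

Let $G=(V,E,w)$ be connected, with $n\ge2$ and with parallel edges merged. In the *Minor-Aggregation model* [ZGY+22, GZ22], both vertices and edges compute. A round has three steps.

1. The edges select a subset of $E$ to contract for this round. This defines supernodes.
2. Each vertex supplies an $\tilde O(1)$-bit value and learns the aggregate over its supernode.
3. Each edge between supernodes learns the aggregates at its two ends and supplies a value to each end. Each vertex learns the aggregate of the values supplied to its supernode.

Our own procedures use only sums and minima as aggregates. An algorithm can be run on a minor of $G$, and on vertex-disjoint connected subgraphs simultaneously. From now on, rounds are Minor-Aggregation rounds and all algorithms are deterministic.

**Theorem 3.1** ([GZ22, Theorem 17], [RGH+22, Theorem B.9]). *One round can be simulated deterministically in $\tilde O(\sqrt n+D)$ CONGEST rounds, and in $\tilde O(D)$ CONGEST rounds if $G$ excludes a fixed minor. If local computations take $\tilde O(1)$ time, it can also be simulated with $\tilde O(m)$ work and $\tilde O(1)$ depth.*

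**Lemma 3.2** ([GZ22]). *In $\tilde O(1)$ rounds, the trees of a forest in $G$ can be rooted, and every vertex can learn the sum of given $\tilde O(1)$-bit values over its subtree.*

Set $\epsilon=1/100$. We fix an integer $\ell=\Theta(\log n)$ and multiply all weights by $100\ell$. We choose $\ell$ so that vertex IDs have $\ell$ bits and, after this scaling, $n\le w(E)\le2^\ell$. Our $\tilde O(1)$ parameters are bounded by fixed polynomials in $\ell$. By taking $\ell$ above an absolute constant, we may assume that each of these polynomials is less than $2^\ell$.

An edge is identified by the IDs of its endpoints, and a connected vertex set by its smallest ID.

### 3.2 2-respecting cuts

For $S\subseteq V$, let $\partial S$ be the set of edges with exactly one endpoint in $S$. The cut $S$ *$k$-respects* a forest $F$ if $|F\cap\partial S|\le k$. All forests have vertex set $V$.

**Theorem 3.3** ([GZ22, Theorem 40]). *Given a spanning tree $T$ of $G$, a lightest cut that 2-respects $T$ can be found deterministically in $\tilde O(1)$ rounds.*

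Until Section 8, we fix an integer $\lambda\in[100\ell,2^\ell]$. A cut $S$ is *light* if $w(\partial S)\le2\lambda$.

### 3.3 Useful notation and subroutines

We write $x(A)=\sum_{e\in A}x(e)$ and $r_+=\max\{r,0\}$. Inequalities between vectors are coordinatewise.

**Selection.** Suppose a connected set owns items, held by its vertices or incident edges, with distinct IDs and integer multiplicities. List all copies of the items in order of ID. Binary search on the ID finds the item containing the $i$-th copy, and the number of copies before that item, in $\tilde O(1)$ rounds. So every item can learn how many of its copies lie in a given interval of the list.

**Hashing.** For a prime $p$, an element $\alpha\in\mathbb F_p$ and a string $s\in\{0,1\}^{2\ell}$, let $\mathrm{hash}_\alpha(s)=\sum_{i=0}^{2\ell-1}s_i\alpha^i$. Shorter IDs are padded with zeros. Two distinct strings collide for at most $2\ell$ values of $\alpha$, since their difference is a nonzero polynomial of degree less than $2\ell$.

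**Tests.** A *test* is an edge set $A$ together with a connected vertex set, its *host*. Every edge of $A$ has an endpoint in the host and knows that it belongs to $A$. A *layer* is a collection of tests with disjoint hosts. If each edge $e$ knows $x(e)$, the sums $x(A)$ for a whole layer take $O(1)$ rounds.

## 4 Decompositions

### 4.1 Fragment decomposition

We cut a forest into vertex-disjoint rooted subtrees, called *fragments*. A *branch* is a component that remains when the root of a fragment is removed from it. The construction uses the critical vertices of Gazit, Miller and Teng [GMT88].

**Lemma 4.1.** *Let $F$ be a forest with $q$ components, whose vertices have nonnegative loads of total $Z$, and let $\theta>0$. In $\tilde O(1)$ rounds we can cut $F$ into at most $q+2Z/\theta$ fragments so that every branch has load less than $\theta$.*

*Proof.* Root the trees. Let $s(v)$ be the load of the subtree of $v$, and let $r(v)=\lfloor s(v)/\theta\rfloor$ be its *rank*. Call $v$ *critical* if its rank is positive and exceeds the rank of each child. Delete the parent edge of every critical vertex. This takes $\tilde O(1)$ rounds by Lemma 3.2.

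We show by induction that the subtree of a vertex $v$ of positive rank has at most $2r(v)-1$ critical vertices. Let $j$ be the number of children of positive rank. Their ranks sum to at most $r(v)$, and subtrees of rank zero contain no critical vertex. If $j=0$, the count is $1$. If $j\ge2$, it is at most $2r(v)-j+1$. If $j=1$, either $v$ is not critical or that child has rank at most $r(v)-1$, and the bound holds in both cases. Summing over the roots bounds the number of fragments.

The top vertex $u$ of a branch is not critical. If $r(u)=0$, the branch has load less than $\theta$. Otherwise, following children of equal rank leads to a critical vertex $u'$. The branch avoids the subtree of $u'$, so its load is at most $s(u)-s(u')<\theta$. ∎

### 4.2 Core decomposition

Let $H$ be a loopless minor of $G$, possibly with parallel edges. We call its vertices *nodes*. Its edges have capacities $c=w/\theta$, where $\theta=2^i$ for an integer $i$ with $|i|\le\ell$. Each node $v$ has $\mu(v)$ *tokens*, where $\mu(v)\in\{1,2,4,\dots\}$ is at least the total capacity at $v$. The total number of tokens is $\nu_0\le4^\ell$.

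**Lemma 4.2 (Core decomposition lemma).** *Let $1\le\Lambda=\tilde O(1)$. In $\tilde O(1)$ rounds we can partition the nodes of $H$ into cores, with every node learning an ID of its core, so that:*

1. *The edges between different cores have total capacity at most $\nu_0/32$.*
2. *Every node set $S$ with $c(\partial S)\le\Lambda$ satisfies*
$$\sum_{\text{cores }C}\min\{\mu(C\cap S),\mu(C\setminus S)\}=O(\Lambda\ell^{11}).$$

Cores need not be connected. We use the following parameters:

- $L=2\ell+1$;
- $\eta$ is the largest power of two that is at most $1/(2048L^2)$;
- $t=(2048L/\eta^2)^2=O(\ell^{10})$;
- $\kappa$ is the smallest power of two that is at least $10L^2t\Lambda$.

A *cluster* is a connected induced subgraph of $H$.

**Claim 4.3.** *In $\tilde O(1)$ rounds inside a cluster with $\nu$ tokens, we can find one of the following.*

- *A split: a cut of the cluster with at least $\eta\nu/5$ tokens on each side and capacity at most $6\nu/(\eta\sqrt t)$.*
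- *A core: a node set $C$ with $\mu(C)\ge63\nu/64$ and the following property. If the boundary of $S$ inside the cluster has capacity $c_S\le\Lambda$, then $\min\{\mu(C\cap S),\mu(C\setminus S)\}\le8Lt\,c_S$.*

We first derive the lemma from the claim.

*Proof of Lemma 4.2.* Start with the components of $H$ as clusters, and apply the claim to all clusters in parallel. After a split, the components of the two sides become new clusters. When a core is found, the cluster is finished, and its other nodes become singleton cores.

A split shrinks the number of tokens by a factor of at most $1-\eta/5$, so splits occur in at most $5L/\eta$ iterations. Their total capacity is at most $(5L/\eta)\cdot6\nu_0/(\eta\sqrt t)\le\nu_0/64$. The nodes left outside the cores of their clusters hold at most $\nu_0/64$ tokens, so their edges add at most $\nu_0/64$. This proves item 1.

The finished clusters are disjoint, and singleton cores contribute zero to the sum in item 2. So that sum is at most $8Lt\Lambda$. ∎

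### 4.3 Proof of Claim 4.3

We diffuse from sparser and sparser sets of tokens. If a diffusion fails to spread out, it gives a split. If all of them spread out, we use them to select the core. Throughout this subsection, degrees and boundaries are taken inside the cluster.

**The walk.** Let $c(u,v)$ be the total capacity between nodes $u$ and $v$, and let $\deg(u)$ be the total capacity at $u$. For a token $a$ of $u$ and a token $b$ of $v$, define
$$P(a,b)=\frac{c(u,v)}{2\mu(u)\mu(v)}\quad\text{if }u\ne v,\qquad P(a,b)=\frac1{\mu(u)}\Big(1-\frac{\deg(u)}{2\mu(u)}\Big)\quad\text{if }u=v.$$
The matrix $P$ is symmetric and stochastic. The vector $Pf$ is constant on each node, and it depends only on the sums of $f$ over the nodes. Thus applying $P$ takes $O(1)$ rounds. All denominators are powers of two, so $\tilde O(1)$ applications can be carried out exactly with $\tilde O(1)$ bits.

If $g$ is constant on each node, then
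$$g^\top(I-P)g=\tfrac12\sum_{e=uv}c(e)(g(u)-g(v))^2\le\|g\|_2^2.\tag{1}$$
The matrix $P$ vanishes on the orthogonal complement of these vectors. So all its eigenvalues lie in $[0,1]$.

Write $\operatorname{avg}f$ for the average of $f$ over the $\nu$ tokens. The *excess* of $f$ is $\operatorname{ex}(f)=\operatorname{avg}\,(f-1)_+$. By convexity, $\operatorname{ex}(Pf)\le\operatorname{ex}(f)$.

**Claim 4.4.** *Let $0\le f\le2$ and $\operatorname{avg}f\le1$, where the values of $f$ are multiples of $2^{-\tilde O(1)}$. If $\operatorname{ex}(P^tf)>\eta$, we can find a split in $\tilde O(1)$ rounds.*

*Proof.* Let $g=P^tf$. Since $r^{2t}(1-r)\le1/(2t)$ on $[0,1]$, equation (1) gives $\sum_{e=uv}c(e)(g(u)-g(v))^2\le4\nu/t$. The total capacity is at most $\nu/2$. By Cauchy–Schwarz,
$$\sum_{e=uv}c(e)\,|g(u)-g(v)|\le\nu\sqrt{2/t}.$$

Consider the sets $\{g>s\}$ for $s\in[1+\eta/4,\,1+\eta/2]$. Each contains at least $\eta\nu/2$ tokens, because $g\le2$ and $\operatorname{ex}(g)>\eta$. Each misses at least $\eta\nu/5$ tokens, by Markov's inequality. The average capacity of their boundaries is at most $(4/\eta)\nu\sqrt{2/t}\le6\nu/(\eta\sqrt t)$.

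The average capacity over an interval of thresholds is a sum over edges, so we can compute it. Repeatedly halve the interval, keeping the half with the smaller average. After $\tilde O(1)$ steps no value of $g$ lies in its interior, and its midpoint defines a split. ∎

**Blocks.** List the tokens by node ID, and let $d=\lfloor\log_2\nu\rfloor\le L-1$. The first $2^d$ tokens form the *root block*, of depth $0$. The children of a block with at least two tokens are its two halves. For a block $Y$ of depth $i$, put
$$u_Y=\frac{\nu}{|Y|}\mathbf 1_Y,\qquad f_Y=P^{it}u_Y,\qquad e_Y=\operatorname{ex}(P^tf_Y).$$
To *examine* $Y$, we locate it by selection, compute these quantities, and try Claim 4.4 on $\min\{f_Y,2\}$. If we obtain a split, we stop. So assume that no examination gives a split. Then every examined block satisfies
$$e_Y\le\eta+\operatorname{avg}\,(f_Y-2)_+.$$

The root block has $f_Y\le2$, so it has $e_Y\le\eta$. The children $Y',Y''$ of $Y$ satisfy $f_{Y'}+f_{Y''}=2P^tf_Y$. Also, $(r-2)_++(r'-2)_+\le(r+r'-2)_+$ for $r,r'\ge0$. Hence, if both children are examined,
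$$\tfrac12(e_{Y'}+e_{Y''})\le e_Y+\eta.\tag{2}$$

Let $\kappa'=\min\{\kappa,2^d\}$ and $h=d-\log_2\kappa'$, and let $X_0$ be the root block. For $i=0,\dots,h$, examine $X_i$ and all its descendants at most $\log_2\kappa'$ levels below it. The $\kappa'$ lowest of these blocks are the *groups* of $X_i$. If $i<h$, let $X_{i+1}$ be the child $Y$ of $X_i$ with the smaller $e_Y$. In total we examine $O(L\kappa)=\tilde O(1)$ blocks. Note that $|X_h|=\kappa'$, and that $\kappa'=\kappa$ if $h>0$.

Put $Q=P^{Lt}$ and $g_Y=Qu_Y$. Then $\operatorname{avg}g_Y=1$ and $\operatorname{ex}(g_Y)\le e_Y$. Applying (2) repeatedly gives
$$\operatorname{ex}(g_{X_i})\le L\eta,\qquad\frac1{\kappa'}\sum_{Y\text{ group of }X_i}\operatorname{ex}(g_Y)\le L\eta.\tag{3}$$

**Scores.** We now assign scores, starting from the sparsest block $X_h$. Informally, $\chi_i(b)$ is high if most groups of $X_i$ send $b$ its share of mass from high-scoring sources. A source $a$ has a high score $\psi_i(a)$ if its mass goes to tokens that have high $\chi_{i+1}$ and are not overloaded.

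Formally, let $\psi_h\equiv1$. For $i=h,\dots,0$, let $\chi_i(b)$ be
$$\frac1{\kappa'}\sum_{Y\text{ group of }X_i}\frac{\big(Q(\psi_iu_Y)\big)(b)}{\max\{1,g_Y(b)\}}$$
rounded down to a multiple of $\eta$. If $i>0$, let
$$\psi_{i-1}=Q\big(\chi_i\cdot\mathbf 1[g_{X_{i-1}}\le2]\big).$$
Products of vectors are pointwise. All scores lie in $[0,1]$ and are constant on each node. Computing them takes $\tilde O(1)$ rounds. The core is $C=\{\chi_0\ge7/8\}$.

**Claim 4.5.** $\mu(C)\ge63\nu/64$.

*Proof.* We have $Q(\psi_iu_Y)\le g_Y$, so the division by $\max\{1,g_Y\}$ loses at most $(g_Y-1)_+$. Since $Q$ preserves averages, (3) gives
$$\operatorname{avg}\chi_i\ge\operatorname{avg}(\psi_iu_{X_i})-L\eta-\eta.$$
For $g=g_{X_{i-1}}$, we have $g\,\chi_i\mathbf 1[g\le2]\ge\chi_i-|g-1|$ pointwise, and $\operatorname{avg}|g-1|=2\operatorname{ex}(g)$. By the symmetry of $Q$,
$$\operatorname{avg}(\psi_{i-1}u_{X_{i-1}})=\operatorname{avg}\big(g\,\chi_i\mathbf 1[g\le2]\big)\ge\operatorname{avg}\chi_i-2L\eta.$$
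Starting from $\operatorname{avg}(\psi_hu_{X_h})=1$, we get $\operatorname{avg}\chi_0\ge1-4L^2\eta\ge1-1/512$. The claim follows from Markov's inequality for $1-\chi_0$. ∎

It remains to show that a cut of small capacity is unbalanced on $C$. The idea is that little mass crosses the cut, so many tokens on one side can score high only if many groups have high-scoring sources on that side. By induction, one side has too few such sources.

**Claim 4.6.** *If $S$ has boundary capacity $c_S\le\Lambda$, then $\min\{\mu(C\cap S),\mu(C\setminus S)\}\le8Lt\,c_S$.*

*Proof.* Identify $S$ with its set of tokens. By complementing $S$ if necessary, assume $|S\cap X_h|\le\kappa'/2$. Since $1-r^{Lt}\le Lt(1-r)$ on $[0,1]$, equation (1) gives
$$B:=\sum_{a\in S,\,b\notin S}Q(a,b)=\mathbf 1_S^\top(I-Q)\mathbf 1_S\le Lt\,c_S/2.$$
Define
$$\tau_i=\frac12+\frac{5B(h-i)}{\kappa},\qquad o_i(b)=\frac\nu{|X_i|}\sum_{a\in X_i\setminus S}Q(a,b).$$
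Then $\tau_0\le3/4$ by the choice of $\kappa$, and $\sum_{b\in S}o_i(b)\le\nu B/|X_i|$. We prove by downward induction on $i$ that
$$\chi_i(b)\le\tau_i+o_i(b)\quad\text{for every token }b.\tag{4}$$

For a token $a$ in a group $Y$ of $X_i$, let
$$\omega(a,b)=\frac{\nu\,Q(a,b)}{|Y|\max\{1,g_Y(b)\}}.$$
For fixed $b$, these numbers sum to at most $1$ over each group, and
$$\chi_i(b)\le\frac1{\kappa'}\sum_{a\in X_i}\omega(a,b)\psi_i(a).$$
The tokens $a\notin S$ contribute at most $o_i(b)$, because $\kappa'|Y|=|X_i|$. We must show that the tokens $a\in S$ contribute at most $\tau_i$.

For $i=h$, they contribute at most $|S\cap X_h|/\kappa'\le1/2$. For $i<h$, they contribute at most $\tau_{i+1}+\Sigma/\kappa$, where
$$\Sigma=\sum_{a\in X_i\cap S}(\psi_i(a)-\tau_{i+1})_+\ \le\sum_{a\in X_i\cap S}\ \sum_{b':\,g_{X_i}(b')\le2}Q(a,b')\,(\chi_{i+1}(b')-\tau_{i+1})_+.$$
The terms with $b'\notin S$ sum to at most $B$. Each $b'$ in the sum satisfies $\sum_{a\in X_i}Q(a,b')\le2|X_i|/\nu$. By induction, the terms with $b'\in S$ therefore sum to at most
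$$\frac{2|X_i|}\nu\sum_{b'\in S}o_{i+1}(b')\le\frac{2|X_i|}{|X_{i+1}|}B=4B.$$
So $\Sigma\le5B$, which proves (4).

By (4), each token $b$ of $C\cap S$ has $o_0(b)\ge1/8$. As $|X_0|>\nu/2$, there are at most $16B\le8Lt\,c_S$ such tokens. ∎

Claims 4.5 and 4.6 complete the proof of Claim 4.3.

## 5 Covering light cuts by tests

We now combine the two decompositions. Recursing on the edges between clusters, and cutting a tree according to the edges attached to it, are both techniques of Spielman and Teng [ST04].

**Lemma 5.1 (Cut covering lemma).** *Let $k$ and $1/\xi$ be positive integers of size $\tilde O(1)$. There is an integer $K=\tilde O(1)$, determined by $k$, $\xi$ and $\ell$, with the following property. Given a forest $F$ with $q$ components, in $\tilde O(1)$ rounds we can compute*

- *an edge set $U_F$ with $w(U_F)\le\xi\lambda q$, and*
- *a family $\mathcal A_F$ of tests in at most $K$ layers, each test of weight at most $K\lambda$.*

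*Moreover, let $x,y\in\mathbb R_{\ge0}^E$ and $\beta,\Delta\ge0$ satisfy $x\le\beta w/\lambda$ and $y(A)\le x(A)+\Delta$ for all $A\in\mathcal A_F$. Then every light cut $S$ that $k$-respects $F$ satisfies*
$$(1-\epsilon)\,y(\partial S\setminus U_F)\le x(\partial S)+\xi\beta+K\Delta.$$

*Proof.* Let $J=\ell+\lceil\log_2(1/\xi)\rceil$. Let $\theta$ be the power of two in $\big(\frac{\xi\lambda}{4kJ},\frac{\xi\lambda}{2kJ}\big]$, and put $\Lambda=k+8kJ/\xi\ge k+2\lambda/\theta$. Let $s=O(\Lambda\ell^{11})$ be a positive integer that bounds the sum in Lemma 4.2. Let $p$ be the smallest prime that is at least $2\ell s/\epsilon$, and set $K=J(k+p^2)$.

**The levels.** Start with $E_1=E$. For $r=1,\dots,J$, do the following.

1. Give each vertex its weighted degree in $E_r$ as its load. Apply Lemma 4.1 to $F$.
2. For each fragment $v$, let $\mu(v)$ be the smallest power of two that is at least $\max\{1,\mathrm{load}(v)/\theta\}$.
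3. Let $H_r$ be the minor whose nodes are the fragments and whose edges are the edges of $E_r$ between distinct fragments, with capacities $w/\theta$. Apply Lemma 4.2 to $H_r$.
4. Let $E_{r+1}$ consist of the edges of $E_r$ between different cores. Put $I_r=E_r\setminus E_{r+1}$.

The total load is $2w(E_r)$, and $\mu(v)\le1+2\,\mathrm{load}(v)/\theta$. So there are at most $q+8w(E_r)/\theta$ tokens. This is at most $4^\ell$, because $1/\theta=\tilde O(1)$. Lemma 4.2 now gives
$$w(E_{r+1})\le\theta q/32+w(E_r)/4.$$
We set $U_F=E_{J+1}$. Then $w(U_F)\le\theta q/24+2^\ell/4^J\le\xi\lambda q$. The sets $I_1,\dots,I_J$ partition $E\setminus U_F$.

**The tests.** Level $r$ has two kinds of tests.

- Each branch hosts the set of edges of $I_r$ that have an endpoint in it. This test has weight less than $\theta$.
- Each fragment $v$ with $\mu(v)\le s$ hosts a test $A_{v,\alpha,j}$ for all $\alpha,j\in\mathbb F_p$. It consists of the edges of $I_r$ from $v$ to fragments $v'\ne v$ with $\mathrm{hash}_\alpha(v')=j$. Its weight is at most $s\theta$.

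These tests form $J(1+p^2)\le K$ layers, and each has weight at most $K\lambda$.

**Moving the cut off the fragments.** Fix $S$ and a level $r$. Let $S'$ be the union of the fragments whose roots lie in $S$. Call a branch *broken* if it contains the lower endpoint of an edge of $F\cap\partial S$. At most $k$ branches are broken.

If a vertex lies in $S\triangle S'$, its path to the root of its fragment crosses $S$. So it lies in a broken branch. Hence every edge of $\partial S\triangle\partial S'$ has an endpoint in a broken branch. It follows that $w(\partial S'\cap E_r)\le2\lambda+k\theta\le\Lambda\theta$. Using the tests of the broken branches, we also get
$$\begin{aligned}y(\partial S\cap I_r)&\le y(\partial S'\cap I_r)+k(\beta\theta/\lambda+\Delta),\\ x(\partial S'\cap I_r)&\le x(\partial S\cap I_r)+k\beta\theta/\lambda.\end{aligned}\tag{5}$$

**Covering the moved cut.** The set $S'$ divides each core into two sides. In each core pick a side with at most half of the tokens, and let $\mathcal M$ be the set of all fragments on the picked sides. By Lemma 4.2, $\mu(\mathcal M)\le s$. In particular $|\mathcal M|\le s$, and every $v\in\mathcal M$ hosts the tests $A_{v,\alpha,j}$.

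Both ends of an edge of $I_r$ lie in the same core. So the edge belongs to $\partial S'$ if and only if exactly one of its ends lies in $\mathcal M$.

For a fixed $\alpha$, consider the tests $A_{v,\alpha,j}$ with $v\in\mathcal M$ and $j\notin\mathrm{hash}_\alpha(\mathcal M)$. They are disjoint subsets of $\partial S'\cap I_r$, and there are at most $sp$ of them. They miss an edge of $\partial S'\cap I_r$ only if its end outside $\mathcal M$ collides with a member of $\mathcal M$. For each edge, this happens for at most $2\ell s\le\epsilon p$ values of $\alpha$. Averaging over $\alpha$ gives
$$(1-\epsilon)\,y(\partial S'\cap I_r)\le x(\partial S'\cap I_r)+sp\Delta.$$
Together with (5), this yields
$$(1-\epsilon)\,y(\partial S\cap I_r)\le x(\partial S\cap I_r)+2k\beta\theta/\lambda+(k+sp)\Delta.$$
Finally, sum over $r$, and use $2kJ\theta/\lambda\le\xi$ and $s\le p$. ∎

## 6 Deterministic rounding

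Consider $\tilde O(1)$ forests in which some components are designated as *choosers*. Each chooser holds $2^b$ *tickets*, where $0\le b\le\ell$. Each ticket is labeled by an edge leaving the chooser, and every edge knows how many tickets of each chooser it labels. Let $x(e)$ be $2^{-b}$ times the total number of tickets labeled $e$.

**Lemma 6.1.** *Let $M=\tilde O(1)$ be a power of four with $M\ge100\ell^4$. Let $\mathcal A$ be a family of tests in $\tilde O(1)$ layers, with $x(A)\le M$ for all $A\in\mathcal A$. In $\tilde O(1)$ rounds every chooser can pick one of its tickets so that*
$$y(A)\le x(A)+10\ell^2\sqrt M\quad\text{for all }A\in\mathcal A,$$
*where $y(e)$ is the number of picked tickets labeled $e$.*

As in [GGR23], we replace each random choice by a walk with small steps, and derandomize each step with a pessimistic estimator [Rag88]. The tests have small mass, so almost pairwise independence [AGHP92] suffices. We can then try all seeds.

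*Proof.* There are $b$ stages, and in each stage every chooser discards half of its tickets. Let $p_X$ be the distribution of the label of a uniformly random current ticket of chooser $X$. We show that a stage increases each sum $\sum_Xp_X(A)$ by at most $10\ell\sqrt M$, provided that all these sums are at most $2M$ when it starts. Since $10\ell^2\sqrt M\le M$, this condition holds throughout, and the lemma follows.

**One stage.** By selection, $X$ divides its tickets into two halves, with distributions $p_X+d_X$ and $p_X-d_X$. Then $|d_X(A)|\le p_X(A)\le1$. We need signs $\sigma_X$ with $\sum_X\sigma_Xd_X(A)\le10\ell\sqrt M$ for all tests.

Let $\delta=1/(2\sqrt M)$, and start with all $\sigma_X=0$. Call $X$ *active* while $|\sigma_X|<1$. In each of $8\ell M$ steps, every active $X$ adds $\delta r_X$ to $\sigma_X$, for a sign $r_X$ defined as follows.

Name each chooser by its forest index and component ID. Let $p$ be the smallest prime that is at least $4\ell M$. A *seed* consists of $\alpha\in\mathbb F_p$, a bit $s_0$ and a string $s\in\{0,1\}^{\lceil\log_2p\rceil}$. Writing hash values in binary, put
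$$r_X=(-1)^{s_0+\langle s,\,\mathrm{hash}_\alpha(X)\rangle}.$$
For a uniform seed, $\mathbb E\,r_X=0$. For $X\ne X'$, the value $\mathbb E\,r_Xr_{X'}$ equals the probability of a hash collision, so it lies in $[0,1/(2M)]$.

Let $Z_A=\frac1{2M}\sum_{X\text{ active}}r_Xd_X(A)$. This is the increase of $\sum_X\sigma_Xd_X(A)/\sqrt M$ in the step. We have $|Z_A|\le1$, $\mathbb E Z_A=0$, and
$$\mathbb EZ_A^2\le\frac1{4M^2}\Big(2M+\frac{(2M)^2}{2M}\Big)=\frac1M.$$

**The potential.** Each test has a number $\pi_A$, initially $1$, that is multiplied by $1+Z_A+Z_A^2\ge e^{Z_A}$ in each step. After $i$ steps, let
$$\Phi_i=(1+1/M)^{-i}\sum_A\pi_A+(1-\delta^2)^{-i}\sum_X(1-\sigma_X^2).$$
In expectation, $\pi_A$ grows by a factor of at most $1+1/M$. For an active $X$, the value $1-\sigma_X^2$ drops in expectation by $\delta^2\ge\delta^2(1-\sigma_X^2)$. For the other choosers it stays zero. So some seed does not increase the potential, and we use the first such seed.

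Initially $\Phi_0\le n\cdot\tilde O(1)$, so $\Phi_0<\delta e^{2\ell}$. After the last step, every chooser has $1-\sigma_X^2\le\Phi_0e^{-2\ell}<\delta$. Since $\sigma_X$ is a multiple of $\delta$, it equals $\pm1$. Also $\pi_A\le\Phi_0e^{8\ell}\le e^{10\ell}$, which gives $\sum_X\sigma_Xd_X(A)\le10\ell\sqrt M$.

**Complexity.** There are $\tilde O(1)$ stages, steps and seeds. For a given seed, each edge computes its contribution to the $Z_A$ from the $\tilde O(1)$ choosers incident to it. We sum these contributions layer by layer, and then compute the two sums in the potential over the whole graph. All summands are dyadic rationals with $\tilde O(1)$ bits. ∎

## 7 Growing the forests

**Lemma 7.1 (Forest growing lemma).** *There are $N,\rho=\tilde O(1)$ with the following property. Suppose $\lambda\le\mathrm{OPT}$, and each edge has a positive cost that is a ratio of $\tilde O(1)$-bit integers. In $\tilde O(1)$ rounds we can compute spanning trees $T_1,\dots,T_N$ and a vector $z\in\mathbb R_{\ge0}^E$ such that:*

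1. $z\le\rho w/\lambda$.
2. $\displaystyle\sum_e\mathrm{cost}(e)z(e)\le\frac2{(1-3\epsilon)\lambda}\sum_e\mathrm{cost}(e)w(e)$.
3. *Every light cut $S$ satisfies* $\displaystyle\frac1N\sum_j|T_j\cap\partial S|\le\frac{z(\partial S)+\epsilon}{1-3\epsilon}$.

### 7.1 The procedure

The order of the parameters matters, since $K$ must not depend on $N$. First set
$$\gamma=\frac\epsilon{2\ell},\qquad\Pi=\frac\ell\gamma,\qquad\rho=\frac\Pi\gamma,\qquad k=\frac{3\rho}\epsilon,\qquad\xi=\frac{\epsilon\gamma}{2\Pi}.$$
Take $K$ from Lemma 5.1 for these $k$ and $\xi$. Then put
$$N=\frac{1600\,\ell^4\Pi^2K^3}{\epsilon^2\gamma}.$$
Let $M$ be the power of four in $[NK/\gamma,\,4NK/\gamma)$. Let $\beta=N/\gamma$ and $\Delta=10\ell^2\sqrt M$. Then $M\ge100\ell^4$, and
$$\xi\beta+K\Delta\le\frac{\epsilon N}{2\Pi}+\frac{\epsilon N}{2\Pi}=\frac{\epsilon N}\Pi.\tag{6}$$
Let $2^b$ be the power of two in $(\gamma\lambda,2\gamma\lambda]$. Since $100\ell\le\lambda\le2^\ell$, we have $0\le b\le\ell$.

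Put $\lambda'=(1-3\epsilon)\lambda/2$. For $q\ge1$, let $\tau_q$ be the least $\tau\ge0$ such that the edges of cost greater than $\tau$ have total weight at most $\lambda'q$. Distinct costs differ by at least $2^{-\tilde O(1)}$. So binary search identifies the edges of cost greater than $\tau_q$ in $\tilde O(1)$ rounds.

> **Algorithm 1: Schematic algorithm for growing the forests.**
>
> Start with $N$ edgeless forests $F_1,\dots,F_N$ and $z=0$. All forests always have the same number $q$ of components. While $q\ge2$, perform the following *phase*.
>
> 1. Apply Lemma 5.1 to every $F_j$.
> 2. Call an edge *unsafe* if it lies in $U_{F_j}$ for more than $\epsilon N$ indices $j$. Call it *allowed* if it is not unsafe and its cost is at most $\tau_q$.
> 3. In each forest, find a bit position and $\lceil\gamma q\rceil$ components whose IDs agree in that position. Each of them must have allowed edges of total weight at least $2\gamma\lambda$ to components with the opposite bit. These $\lceil\gamma q\rceil$ components are the choosers. If this is impossible, abort.
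> 4. Each chooser lists those allowed edges, taking $w(e)$ copies of $e$. The first $2^b$ copies are its tickets. Define $x$ from the tickets of all the forests, as in Section 6.
> 5. Apply Lemma 6.1 with the tests $\bigcup_j\mathcal A_{F_j}$. Each chooser adds the edge it picked to its forest. Add $x/N$ to $z$.

### 7.2 Proof of Lemma 7.1

**Claim 7.2.** *Algorithm 1 stops within $\tilde O(1)$ rounds, and $z\le\rho w/\lambda$ throughout. If $\lambda\le\mathrm{OPT}$, it does not abort and it outputs spanning trees.*

*Proof.* In a forest, each new edge joins a different chooser to a component that is not a chooser. So no cycle arises, and $q$ drops by exactly $\lceil\gamma q\rceil$. Since $n(1-\gamma)^\Pi<1$, there are at most $\Pi$ phases.

In each forest, an edge $e$ labels at most $w(e)$ tickets. Hence $x\le Nw/2^b\le\beta w/\lambda$. Summing over the phases gives $z\le\rho w/\lambda$. It also follows that $x(A)\le\beta K\le M$ for every test, so Lemma 6.1 applies. Step 3 is done by trying all $2\ell$ pairs of a position and a bit value, and then using selection. Thus a phase takes $\tilde O(1)$ rounds.

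Now let $\lambda\le\mathrm{OPT}$. The unsafe edges weigh at most $\xi\lambda q/\epsilon\le\epsilon\lambda q/2$. So the edges that are not allowed weigh at most $(1-2\epsilon)\lambda q/2$.

Fix a forest. Each of its components has boundary weight at least $\lambda$. If less than $\epsilon\lambda$ of this weight is allowed, then more than $(1-\epsilon)\lambda$ is not. This can happen for at most $(1-2\epsilon)q/(1-\epsilon)\le(1-\epsilon)q$ components.

So at least $\epsilon q$ components have allowed boundary weight at least $\epsilon\lambda$. For each of them there is a bit position in which at least $\epsilon\lambda/\ell=2\gamma\lambda$ of this weight goes to components with the opposite bit. At least $\epsilon q/(2\ell)=\gamma q$ of them share both the position and the value of the bit. Hence step 3 succeeds. ∎

**Claim 7.3.** *Item 2 of Lemma 7.1 holds.*

*Proof.* A phase with $q$ components adds total mass $\lceil\gamma q\rceil$ to $z$, on edges of cost at most $\tau_q$. The sequence $\tau_i$ is nonincreasing. So the added cost is at most the sum of $\tau_i$ over $q-\lceil\gamma q\rceil<i\le q$. These ranges are disjoint for different phases.

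Let $W(s)$ be the weight of the edges of cost greater than $s$. If $\tau_i>s\ge0$, then $W(s)>\lambda'i$. Therefore
$$\sum_e\mathrm{cost}(e)z(e)\le\sum_{i\ge1}\tau_i=\int_0^\infty|\{i:\tau_i>s\}|\,ds\le\int_0^\infty\frac{W(s)}{\lambda'}\,ds=\frac1{\lambda'}\sum_e\mathrm{cost}(e)w(e).\qquad∎$$

**Claim 7.4.** *After $i$ phases, every light cut $S$ satisfies*
$$\frac{1-3\epsilon}N\sum_j|F_j\cap\partial S|\le z(\partial S)+\frac{i\epsilon}\Pi.$$

*Proof.* Both sides are zero for $i=0$. Suppose the bound holds at the start of a phase. Since $z(\partial S)\le2\rho$, the average of $|F_j\cap\partial S|$ is at most $(2\rho+\epsilon)/(1-3\epsilon)\le\epsilon k$. Call $j$ *good* if $S$ $k$-respects $F_j$. At most $\epsilon N$ indices are not good.

Let $y$ count the edges picked in this phase. Every picked edge is allowed, so it lies outside $U_{F_j}$ for at least $(1-2\epsilon)N$ good indices $j$. Thus
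$$(1-2\epsilon)N\,y(\partial S)\le\sum_{j\text{ good}}y(\partial S\setminus U_{F_j}).$$
Lemma 6.1 gives $y(A)\le x(A)+\Delta$ for the tests of every forest. By Lemma 5.1 and (6), each term on the right is at most $(x(\partial S)+\epsilon N/\Pi)/(1-\epsilon)$. Hence
$$(1-3\epsilon)\,y(\partial S)\le x(\partial S)+\epsilon N/\Pi.$$
The phase increases $\sum_j|F_j\cap\partial S|$ by $y(\partial S)$, and it increases $z(\partial S)$ by $x(\partial S)/N$. This completes the induction. ∎

There are at most $\Pi$ phases, so Claim 7.4 gives item 3. This proves Lemma 7.1.

## 8 The min-cut algorithm

### 8.1 A schematic algorithm for tree packing

> **Algorithm 2: Schematic algorithm for deterministic tree packing.**
>
> Start with $\lambda=100\ell$. While $\lambda\le2^\ell$:
>
> 1. Set all costs to $1$.
> 2. Repeat $R=\rho\ell/\epsilon^2$ times: run Algorithm 1, record its trees, and multiply each $\mathrm{cost}(e)$ by $1+\frac{\epsilon\lambda z(e)}{\rho w(e)}$. If Algorithm 1 aborts, go to step 3.
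> 3. Replace $\lambda$ by $\lfloor1.01\lambda\rfloor$.
>
> Output all recorded trees.

*Proof of Theorem 1.2.* There are $O(\ell)$ values of $\lambda$, and the costs remain ratios of $\tilde O(1)$-bit integers. So the algorithm takes $\tilde O(1)$ rounds and outputs $\tilde O(1)$ spanning trees. One value of $\lambda$ satisfies $\lambda\le\mathrm{OPT}\le1.01\lambda$. Fix it, and let $\bar z$ be the average of its $R$ vectors $z$.

The sum $\Psi=\sum_e\mathrm{cost}(e)w(e)$ is initially at most $2^\ell$. By item 2 of Lemma 7.1, each repetition multiplies it by at most $1+\frac{2\epsilon}{(1-3\epsilon)\rho}$. On the other hand, $1+\epsilon u\ge e^{\epsilon u/(1+\epsilon)}$ for $u\in[0,1]$. By item 1, at the end every edge satisfies
$$\frac\epsilon{1+\epsilon}\cdot\frac{R\lambda\bar z(e)}{\rho w(e)}\le\ln\mathrm{cost}(e)\le\ln\Psi\le\ell+\frac{2\epsilon R}{(1-3\epsilon)\rho}.$$
Rearranging gives
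$$\frac{\lambda\bar z(e)}{w(e)}\le(1+\epsilon)\Big(\epsilon+\frac2{1-3\epsilon}\Big)<2.1.$$

Let $S$ be a cut with $w(\partial S)\le\frac43\mathrm{OPT}\le1.35\lambda$. This cut is light. By item 3, its average number of edges in the $RN$ trees is at most
$$\frac{2.1\cdot1.35+0.01}{0.97}<3.$$
So it 2-respects one of the trees. ∎

### 8.2 The min-cut algorithm for weighted graphs

*Proof of Theorem 1.1.* Apply Theorem 3.3 to each tree from Theorem 1.2, and keep the lightest cut found. Every candidate is a cut of $G$, and a min-cut 2-respects one of the trees. So the result is a min-cut.

Removing its one or two tree edges leaves at most three subtrees. Contract them, and broadcast the IDs of the subtrees at the ends of the removed edges. Every vertex then knows its side. Dividing the cut value by $100\ell$ undoes the scaling. The algorithm takes $\tilde O(1)$ rounds, and Theorem 3.1 gives the CONGEST bound. ∎

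### 8.3 Other models

*Proof of Corollary 1.3.* Items 1 and 2 follow from Theorem 3.1, since all local computations take $\tilde O(1)$ time.

For item 3, a cut query returns $w(\partial S)$. Three queries give the total weight between a vertex $v$ and a set not containing $v$. This provides two operations.

- For a known function $\phi$ of vertex pairs with $\tilde O(1)$-bit dyadic values, we can compute $\sum_u\phi(v,u)w(v,u)$ with $\tilde O(1)$ queries. We treat each bit of the positive and negative parts of $\phi$ separately.
- For a known set of vertex pairs, binary search finds an edge of $G$ at $v$ in this set, if one exists. So Borůvka's algorithm finds the components formed by the edges of $G$ in the set with $\tilde O(n)$ queries.

The second operation handles disconnected inputs. For a connected input we simulate Algorithm 2, storing the states of all vertices.

Call an edge *exposed* once a selection has returned it, and query its weight at that time. There are $\tilde O(n)$ exposed edges. They include all forest edges, so Lemma 3.2 needs no queries.

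An unexposed edge $e$ has either none or all of its $w(e)$ copies in each interval of tickets. Hence $x(e)/w(e)$, $d_X(e)/w(e)$, $z(e)/w(e)$ and $\mathrm{cost}(e)$ can be computed without knowing $w(e)$. The other uses of edge weights are in degrees, applications of $P$, threshold searches and selections, and these are linear sums. By induction over the steps, every decision of an unexposed edge is a known function of its endpoints. Likewise, every value it adds to a sum is $w(e)$ times a known function of its endpoints. The two operations therefore simulate each round with $\tilde O(n)$ queries.

Finally, the lightest cut that 2-respects a given tree can be found deterministically with $O(n\log n)$ cut queries. This is the algorithm of [GMW21], as implemented in [Lee26]. We apply it to each of the $\tilde O(1)$ trees. ∎
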